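\documentclass[12pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Co}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\title{\bf Infinitely many solutions of asymmetric critical problems in dimensions three, four, and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the critical Ambrosetti-Prodi problem $-\Delta u = \lambda u + u_+^{2^\ast-1} + h$ in an arbitrary smooth bounded domain in $\R^N$, $N = 3, 4, 5$, where $\lambda$ is not an eigenvalue. We show that it has infinitely many solutions as soon as it has one nondegenerate solution that is negative somewhere. This proves the Lazer-McKenna conjecture for the critical exponent in the remaining dimensions, with infinitely many solutions for each fixed value of the parameter. We also obtain infinitely many solutions when $h = 0$, $\lambda > \lambda_1$, and $N = 4, 5$. Neither the functional nor the domain has any symmetry. The proofs use a new linking between many bubbles placed on closed curves and dyadic configurations of points.
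\end{abstract}

\section{Introduction}

The work of Ambrosetti and Prodi \cite{AP} showed that the number of solutions of an elliptic problem with an asymmetric nonlinearity depends on the eigenvalues that the nonlinearity crosses. When it crosses infinitely many, the conjecture of Lazer and McKenna \cite{LM} predicts that the number of solutions is unbounded as the forcing term grows in the direction of the first eigenfunction. For subcritical powers this was confirmed by Dancer and Yan \cite{DY}. The critical case is the problem
\begin{equation} \label{1.1}
\left\{\begin{aligned}
- \Delta u & = \lambda u + u_+^{2^\ast - 1} + h && \text{in } \Omega\\
u & = 0 && \text{on } \partial\Omega,
\end{aligned}\right.
\end{equation}
where $\Omega \subset \R^N$ is a smooth bounded domain, $N \ge 3$, $2^\ast = 2N/(N-2)$, $u_\pm = \max\{\pm u,0\}$, and $h \in L^\infty(\Omega)$. Let $\lambda_1 < \lambda_2 \le \cdots$ be the Dirichlet eigenvalues of $-\Delta$ and let $\varphi_1 > 0$ be a first eigenfunction. Throughout the paper $\lambda \in \R$ is not an eigenvalue.

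If $h = t\varphi_1$ and $t(\lambda - \lambda_1) > 0$, then $t\varphi_1/(\lambda_1 - \lambda)$ is a negative solution of \eqref{1.1}. For $\lambda > \lambda_1$, a second solution was found by de Figueiredo and Yang \cite{dFY} when $N \ge 7$ and by Calanchi and Ruf \cite{CR} when $N \ge 6$. The latter paper reaches $N = 3, 4, 5$ only after a subcritical superlinear term is added to the equation. For $\lambda > 0$, the Lazer-McKenna conjecture was proved by Li, Yan, and Yang \cite{LYY} when $N \ge 7$ and by Wei and Yan \cite{WY1} when $N \ge 6$. These restrictions have a common cause. A bubble of width $\eps$ placed on a negative background raises the energy by a multiple of $\eps^{(N-2)/2}$, and the linear term cannot compensate for this when $N \le 5$. To our knowledge, in these dimensions even the existence of a second solution has been open for general domains.

A solution $u_0$ of \eqref{1.1} is called nondegenerate if $-\Delta - \lambda - (2^\ast - 1)\, (u_0)_+^{2^\ast - 2}$ has trivial kernel in $H^1_0(\Omega)$. We prove the following.

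\begin{theorem} \label{T1}
Let $N \in \{3,4,5\}$. If problem \eqref{1.1} has a nondegenerate solution that is negative at some point of $\Omega$, then it has infinitely many solutions, with pairwise distinct energies.
\end{theorem}

\begin{corollary} \label{C1}
Let $N \in \{3,4,5\}$. If $h \ne 0$ and problem \eqref{1.1} has a nonpositive solution, then it has infinitely many solutions. This is the case for $h = t\varphi_1$ whenever $t(\lambda - \lambda_1) > 0$, and for $h = t\varphi_1 + h_0$ with $h_0 \in L^\infty(\Omega)$ whenever $t(\lambda - \lambda_1)$ is sufficiently large.
\end{corollary}

So the conjecture holds in the three remaining dimensions, and there is no need to let $|t| \to \infty$.

Our second result concerns the unforced problem
\begin{equation} \label{1.2}
\left\{\begin{aligned}
- \Delta u & = \lambda u + u_+^{2^\ast - 1} && \text{in } \Omega\\
u & = 0 && \text{on } \partial\Omega.
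\end{aligned}\right.
\end{equation}
Perera, Yang, and Zhang \cite{PYZ} obtained one nontrivial solution of the $p$-Laplacian version of this problem when $N \ge p^2$ and $\lambda$ lies above the first eigenvalue. For $p = 2$ and low dimensions, much more is true.

\begin{theorem} \label{T2}
Let $\lambda > \lambda_1$. Problem \eqref{1.2} has infinitely many sign-changing solutions in each of the following cases:
\begin{enumerate}
\item[$(i)$] $N = 4$ or $N = 5$,
\item[$(ii)$] $N = 3$ and $\lambda$ lies in a sufficiently small left neighborhood of some $\lambda_j$, $j \ge 2$.
\end{enumerate}
\end{theorem}

We do not treat $p \ne 2$, or the other values of $\lambda$ in \eqref{1.2} when $N = 3$.

The usual sources of many solutions at critical growth are not available here. There is no even functional as in Devillanova and Solimini \cite{DS}, no small parameter as in \cite{LYY,WY1,PRV}, and no rotation group as in Wei and Yan \cite{WY2}. We use instead the permutations of a large number $m$ of bubbles, each of energy $\beta$. We sweep out $\Omega$ by closed curves and consider all ways of placing $m$ bubbles on one of the curves, on top of the given solution $u_0$. The attraction between the bubbles keeps the added energy below $m\beta + o(1)$. When $m$ is a power of two, this family links a set of functions that concentrate at $m$ well separated points where $u_0 < 0$, and on that set the added energy is strictly greater than $m\beta$. Since compactness is lost only in multiples of $\beta$, we obtain solutions whose energies take infinitely many values modulo $\beta$. Thus the term $\eps^{(N-2)/2}$ that obstructs the earlier arguments is what produces our solutions.

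Several ingredients come from earlier work. The use of the attraction between many bubbles is due to Bahri and Coron \cite{BC}, and rings of many bubbles appear in symmetric settings in \cite{WY2}. The dual variational method was applied at critical growth by Ambrosetti and Struwe \cite{AS}. Sweepouts by fibers of maps, and parity counts with the automorphism group of a binary tree, are familiar from waist and equipartition theorems (see Gromov \cite{Gr} and Karasev, Hubard, and Aronov \cite{KHA}). The only topological tool we need is the following standard principle of Borsuk-Ulam type.

\begin{proposition} \label{parity}
Let a finite group act smoothly and freely on a manifold $X$ without boundary, and linearly on a vector space $Y$ with $\dim Y = \dim X$. Let $H : X \times [0,1] \to Y$ be continuous and equivariant, with compact zero set. If the zeros of $H(\cdot,0)$ form one orbit and $H(\cdot,0)$ is a local $C^1$-diffeomorphism near them, then $H(\cdot,1)$ has a zero.
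\end{proposition}

Indeed, $H$ is a homotopy of sections of a vector bundle over the orbit manifold, and it preserves the mod $2$ intersection number with the zero section.

\section{Proof of Theorem \ref{T1}}

From now on $N \in \{3,4,5\}$. Put $q = 2^\ast$ and $r = 2N/(N+2)$, so that $1/q + 1/r = 1$ and $1/r - 1/2 = 1/N$. We write $|\cdot|_s$ for the $L^s$-norm, $\ip{f}{g} = \int fg$, $d(x) = \operatorname{dist}(x,\partial\Omega)$, and $tB$ for the ball concentric with a ball $B$ and $t$ times as large. Let $S$ be the best Sobolev constant, and set
\[
M = S^{N/2}, \qquad \beta = M/N.
\]

Let $\Gamma$ be the fundamental solution of $-\Delta$, and let $G_0$ and $G$ be the Dirichlet Green functions of $-\Delta$ and $-\Delta - \lambda$. The same letters denote the corresponding integral operators. With $a = (N-3)/2$, we have
\begin{equation} \label{green}
0 \le G_0 \le \Gamma, \qquad \Gamma(x-y) - G_0(x,y) \le C d(x)^{2-N}, \qquad |G - G_0| \le C |x-y|^{-a}.
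\end{equation}
The first two estimates follow from the maximum principle. For the third, write $G - G_0 = \lambda G_0^2 + \lambda^2 G_0 G G_0$. Since $N \le 5$, the kernel of $G_0^2$ is $O(|x-y|^{-a})$ and the functions $G_0(x,\cdot)$ are bounded in $L^r$. As $G$ maps $L^r$ into $L^q$, the kernel of $G_0 G G_0$ is bounded. In particular $|G| \le C\Gamma$, and we have
\begin{gather}
\label{far} |\ip{Gf}{g}| \le C |f|_r |g|_r, \qquad |Gf(x)| \le C t^{-(N-2)/2} |f|_r \quad \text{if } f = 0 \text{ in } B(x,t),\\
\label{self} \iint \frac{f(x) f(y)}{|x-y|^a}\, dx\, dy \le C |f|_1^{1 + 1/(N-2)} \quad \text{if } f \ge 0,\ |f|_r^r = M.
\end{gather}
Here \eqref{self} follows from H\"older's inequality between the kernels $1$ and $|x-y|^{2-N}$.

Let $w = Gh$. The weak solutions of \eqref{1.1} belong to $C^1(\overline\Omega)$ by elliptic regularity. They are the critical points of
\[
\Phi(u) = \frac12 \int_\Omega \big(|\nabla(u-w)|^2 - \lambda (u-w)^2\big)\, dx - \frac1q \int_\Omega u_+^q\, dx, \quad u \in H^1_0(\Omega),
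\]
which differs from the usual energy by a constant. We work with the dual functional
\[
J(f) = \frac1r\, |f|_r^r - \frac12 \ip{Gf}{f} - \ip{w}{f}, \qquad f \in \Co = \{f \in L^r(\Omega) : f \ge 0\}.
\]
For $f \in \Co$, put $u_f = Gf + w$, $\tilde f = (u_f)_+^{q-1}$, and
\[
D(f) = \ip{J'(f)}{f - \tilde f} = \int_\Omega \big[(f^{r-1} - \tilde f^{r-1})(f - \tilde f) + (u_f)_-\, f\big]\, dx \ge 0.
\]
For $s \ge 0$ and $u \in \R$, let $Y(s,u) = s^r/r - us + u_+^q/q$. This function is convex in $s$ and attains its minimum value $0$ at $s = u_+^{q-1}$. Hence
\begin{equation} \label{dual}
0 \le J(f) - \Phi(u_f) = \int_\Omega Y(f,u_f)\, dx \le D(f).
\end{equation}
If $u$ is a solution and $f = u_+^{q-1}$, then $u_f = u$ and $J(f) = \Phi(u)$.

\begin{lemma} \label{PS}
Let $f_n \in \Co$ satisfy $J(f_n) \to c$ and $D(f_n)/(1 + |\tilde f_n - f_n|_r) \to 0$. Then $c = \Phi(u) + j\beta$ for some solution $u$ and some integer $j \ge 0$. These can be chosen so that, if $j = 0$, a subsequence of $(f_n)$ converges to $u_+^{q-1}$ in $L^r$.
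\end{lemma}

\begin{proof}
By homogeneity, for each $\eps > 0$ there is $C_\eps \ge 1$ such that
\[
|s-t|^r + |s^{r-1} - t^{r-1}|\, s \le \eps s^r + C_\eps (s^{r-1} - t^{r-1})(s-t) \quad \forall s, t \ge 0.
\]
So $|\tilde f - f|_r^r + |\ip{J'(f)}{f}| \le \eps |f|_r^r + C_\eps D(f)$, and the hypothesis gives
\[
|\tilde f_n - f_n|_r^r + |\ip{J'(f_n)}{f_n}| = o(1)\, (1 + |f_n|_r^r).
\]
Since $|f|_r^r/N = J(f) - \frac12 \ip{J'(f)}{f} + \frac12 \ip{w}{f}$, the sequence $(f_n)$ is bounded. Hence $\tilde f_n - f_n \to 0$ and $D(f_n) \to 0$. Then $u_n = u_{f_n}$ is bounded in $H^1_0(\Omega)$, $\Phi'(u_n) = f_n - \tilde f_n \to 0$, and $\Phi(u_n) \to c$ by \eqref{dual}.

Along a subsequence, $u_n$ converges weakly and a.e.\ to a solution $u$. By the usual Brezis-Lieb splitting, $v_n = u_n - u$ is a Palais-Smale sequence for $\frac12 \int |\nabla v|^2 - \frac1q \int v_+^q$ at the level $c - \Phi(u)$. Testing with $(v_n)_-$ shows that $(v_n)_- \to 0$, so we may replace $v_n$ by $(v_n)_+$. By the global compactness theorem of Struwe \cite{St} and the classification of positive entire solutions \cite{CGS}, the level of a nonnegative, weakly null Palais-Smale sequence of this functional is $j\beta$ for an integer $j \ge 0$, and the sequence tends to zero strongly if $j = 0$ (see also \cite{BC}). The lemma follows.
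\end{proof}

\begin{lemma} \label{deform}
Let $c_1 \le c_2$, and suppose that no solution has energy in $[c_1,c_2] + \beta\Z$. Then there is a continuous map $\eta : \Co \times [0,1] \to \Co$ such that $\eta(f,0) = f$, $J(\eta(f,t)) \le J(f)$, and $J(\eta(f,1)) < c_1$ whenever $J(f) \le c_2$.
\end{lemma}

\begin{proof}
The vector field $(\tilde f - f)/(1 + |\tilde f - f|_r)$ is defined, bounded, and locally Lipschitz on all of $L^r(\Omega)$. Since $\tilde f \ge 0$, variation of constants shows that its forward flow preserves $\Co$. Along this flow $J$ decreases at the rate $D(f)/(1 + |\tilde f - f|_r)$. By Lemma \ref{PS}, this rate is bounded away from zero where $c_1 \le J \le c_2$. So it suffices to follow the flow for a long enough time.
\end{proof}

Now let $u_0$ be a solution that is negative somewhere, and let $f_0 = (u_0)_+^{q-1}$. Fix a ball $B_0$ such that $\overline{2B_0} \subset \Omega$ and $u_0 < 0$ on $\overline{2B_0}$. In both theorems we will verify the following condition.

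\medskip
\noindent
$(H)$ There are a closed ball $P \subset \R^k$ centered at $0$, where $k \ge 0$, a $C^1$-map $P \to L^\infty(\Omega)$, $\sigma \mapsto g_\sigma$, with $g_\sigma \ge 0$, $g_\sigma = 0$ in $B_0$, and $g_0 = f_0$, and a continuous map $L : \Co \to \R^k$ such that:
\begin{enumerate}
\item[$(H_1)$] $J(g_\sigma) < J(f_0)$ for $\sigma \ne 0$.
\item[$(H_2)$] The map $\sigma \mapsto L(g_\sigma)$ is $C^1$, has $0$ as its only zero, and has an invertible derivative there.
\item[$(H_3)$] For each small $\delta > 0$ there is $\kappa > 0$ with the following property. If $g \in \Co$, $L(g) = 0$, and $|g - f_0|_r \le \delta$, then $J(g) \ge J(f_0) + \kappa \int_{B_0} g^r$. If in addition $|g - f_0|_r \ge \delta/2$, then $J(g) \ge J(f_0) + \kappa$.
\end{enumerate}

For $m = 2^l$, set
\[
\tau = m^{7/4 - N}, \qquad \omega = \begin{cases} m^2 \log m & \text{if } N = 3\\ m^{N-1} & \text{if } N = 4, 5, \end{cases} \qquad c_\ast = J(f_0) + m\beta.
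\]
For the rest of this section, $c$ and $C$ denote positive constants independent of $m$.

\begin{proposition} \label{main}
Assume $(H)$. For every sufficiently large $m = 2^l$, there is a solution $u$ of \eqref{1.1} such that
\[
\Phi(u) - \Phi(u_0) \in [c\tau,\, C m^2/\omega] + \beta\Z.
\]
Since $m^2/\omega \to 0$, the energies of the solutions take infinitely many values.
\end{proposition}

The proof requires four lemmas. The first provides the sweepout.

\begin{lemma} \label{sweep}
There is a continuous map $\pi : \overline\Omega \to \R^{N-1}$, with last component $\phi$, such that
\begin{enumerate}
\item[$(i)$] $c\, d \le \phi \le C d$,
\item[$(ii)$] for $0 < t \le 1$, each fiber of $\pi$ is covered by at most $C/t$ sets of diameter at most $t$,
\item[$(iii)$] there is a $C^1$-embedding $\iota$ of the closed unit ball of $\R^N$ into $\frac14 B_0$ such that $\pi \circ \iota$ is affine and has rank $N-1$.
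\end{enumerate}
\end{lemma}

\begin{proof}
Take a $C^1$-triangulation of $\overline\Omega$ (see Munkres \cite{Mu}). It is bi-Lipschitz on each simplex. After a barycentric subdivision, every simplex whose vertices all lie on $\partial\Omega$ is contained in $\partial\Omega$. Let $\pi$ be affine on each simplex of the complex, with $\phi = 0$ at the boundary vertices and $\phi > 0$ at the other vertices. Every $N$-simplex has an interior vertex, so for a generic choice of the remaining values $\pi$ has rank $N-1$ on every $N$-simplex. A fiber then meets each simplex in at most a segment, which gives $(ii)$. A small ball inside a suitable $N$-simplex gives $(iii)$.

The function $\phi$ is Lipschitz on each of finitely many closed sets covering $\overline\Omega$, and it vanishes on $\partial\Omega$. So $\phi \le Cd$. In a simplex with boundary vertices, the distance to the face they span is at most a constant times the sum of the other barycentric coordinates, and hence at most $C\phi$. On the remaining simplices $\phi$ is bounded away from zero. This proves $(i)$.
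\end{proof}

Next we define the dyadic configurations. Label the leaves of the binary tree of depth $l$ by the words $i = (i_1,\dots,i_l) \in \{\pm 1\}^l$, and its $m-1$ inner nodes by the words $v$ of length less than $l$. For $\theta = (\theta_v) \in \mathcal T := (S^{N-1})^{m-1}$, let
\[
y_i(\theta) = \sum_{j=1}^l 2^{-j}\, i_j\, \theta_{(i_1,\dots,i_{j-1})}, \qquad z_i(\theta) = \iota(y_i(\theta)).
\]
If $i$ and $i'$ first differ in position $j$, then $|y_i - y_{i'}| \ge 2^{1-j} - 2\sum_{j < n \le l} 2^{-n} = 2/m$. So we can fix $\rho = c/m$ such that the points $z_i$ are at least $3\rho$ apart. For large $m$, the balls $B_i = B(z_i(\theta),\rho)$ lie in $\frac12 B_0$.

If $v$ has length $j-1$, the means of the $y_i$ over the two branches at $v$ differ by $2^{1-j} \theta_v$. Consequently, for vectors $\theta_v$ in any Euclidean space,
\begin{equation} \label{haar}
(\theta_v) \mapsto (y_i) \text{ is a linear isomorphism onto the space of $m$-tuples with sum zero.}
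\end{equation}
Let $\Sigma$ be the automorphism group of the tree, which has order $2^{m-1}$. Changing the sign of $\theta_v$ and exchanging the vectors attached to the two branches at $v$ has the effect of exchanging the $y_i$ on these branches. So $\Sigma$ acts on $\mathcal T$ by permuting the $y_i$. The action is free because these points are distinct.

Fix $\delta$ so small that $(H_3)$ holds and that
\begin{equation} \label{neg}
G(g \ind_{\Omega \setminus B_0}) + w = u_0 + G\big((g - f_0) \ind_{\Omega \setminus B_0}\big) \le -c \quad \text{in } \tfrac12 B_0 \quad \text{if } |g - f_0|_r \le \delta.
\end{equation}
This is possible by \eqref{far}. Given $\theta \in \mathcal T$ and $f \in \Co$, write
\[
F_i = f \ind_{B_i}, \qquad F = \sum_i F_i, \qquad g = f - F, \qquad A_i = \int_{B_i \setminus \frac12 B_i} f^r\, dx,
\]
and set
\[
\Theta(\theta,f) = |F|_1 + \sum_i A_i^{2/r} + \int_{B_0} g^r\, dx + \frac{\tau}{\delta^2}\, |g - f_0|_r^2.
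\]
Our linking set is defined by the equations
\begin{equation} \label{link}
\int F_i^r\, dx - M = 0, \quad \int (x - z_i)\, F_i^r\, dx = 0 \quad \forall i, \qquad \Theta(\theta,f) - \tau = 0, \qquad L(g) = 0.
\end{equation}
Their left-hand sides are continuous in $(\theta,f)$.

Let $U(x) = [N(N-2)]^{(N-2)/4} (1 + |x|^2)^{-(N-2)/2}$ and $U_\eps = \eps^{-(N-2)/2}\, U(\cdot/\eps)$. Then $\Gamma(U_\eps^{q-1}) = U_\eps$ and $\int U_\eps^q = M$. We will use the stability theorem of Carlen \cite{Ca} for the Hardy-Littlewood-Sobolev inequality: there is $c_N > 0$ such that
\begin{equation} \label{carlen}
|f|_r^2 - S \ip{\Gamma f}{f} \ge c_N \inf_{t \in \R,\ \eps > 0,\ y \in \R^N} \big|f - t\, U_\eps^{q-1}(\cdot - y)\big|_r^2 \quad \forall f \in L^r(\R^N).
\end{equation}

\begin{lemma} \label{ball}
If \eqref{link} holds, then $\frac1r |F_i|_r^r - \frac12 \ip{\Gamma F_i}{F_i} \ge \beta + c A_i^{2/r}$ for each $i$.
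\end{lemma}

\begin{proof}
The left-hand side equals $\beta + \big(|F_i|_r^2 - S \ip{\Gamma F_i}{F_i}\big)/(2S)$. By translation and scaling, we may assume that $B_i$ is the unit ball. In view of \eqref{carlen}, it suffices to show that $A_i^{1/r} \le Cs$ whenever $Z = t\, U_\eps^{q-1}(\cdot - y)$ and $s = |F_i - Z|_r$. Since $A_i \le M$, we may assume that $s$ is small.

The $L^r$-norm of $Z$ outside the unit ball is at most $s$, while $|Z|_r \ge M^{1/r} - s$. So $|y| < 1$ and $\eps$ is small. Then $\int x F_i^r\, dx$ is close to $My$, and hence $|y| \le 1/4$ by \eqref{link}. It follows that on $\{|x| > 1/2\}$ the function $|Z|$ is comparable, with uniform constants, to a multiple of $|x|^{-N-2}$. Therefore
\[
A_i^{1/r} \le s + \|Z\|_{L^r(|x| > 1/2)} \le s + C \|Z\|_{L^r(|x| > 1)} \le Cs. \qedhere
\]
\end{proof}

\begin{lemma} \label{lower}
There is $c_0 > 0$ such that, for all large $m$, \eqref{link} implies $J(f) \ge c_\ast + c_0 \tau$.
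\end{lemma}

\begin{proof}
Each of the four terms of $\Theta$ is at most $\tau$. In particular, $|g - f_0|_r \le \delta$. With $g' = g \ind_{B_0}$, we have
\begin{multline*}
J(f) = J(g) + \sum_i \Big[\frac1r\, |F_i|_r^r - \frac12 \ip{GF_i}{F_i}\Big] - \ip{G(g - g') + w}{F}\\
- \frac12 \sum_{i \ne j} \ip{GF_i}{F_j} - \ip{Gg'}{F}.
\end{multline*}
By \eqref{green}, \eqref{self}, and Lemma \ref{ball}, the first sum is at least
\[
m\beta + c \sum_i A_i^{2/r} - C\tau^{1 + 1/(N-2)}.
\]
The term following it is at least $c\, |F|_1$ by \eqref{neg}. The balls $B_i$ are at least $\rho$ apart, so
\[
\sum_{i \ne j} |\ip{GF_i}{F_j}| \le C \rho^{2-N} \tau^2 \le C m^{-1/4}\, \tau.
\]
To estimate the last term, write $F = F' + F''$, where $F'$ is the restriction of $F$ to $\bigcup_i \frac12 B_i$. Since $g'$ vanishes in each $B_i$ and $|g'|_r \le \tau^{1/r} \le \tau^{1/2}$, \eqref{far} gives
\[
|\ip{Gg'}{F'}| \le C \rho^{-(N-2)/2}\, \tau^{1/2}\, |F|_1 \le C m^{-1/8}\, \tau.
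\]
By H\"older's inequality, $|F''|_r = (\sum_i A_i)^{1/r} \le m^{1/N} \tau^{1/2}$. So
\[
|\ip{Gg'}{F''}| \le C \tau^{1/r}\, m^{1/N} \tau^{1/2} = C (m\tau)^{1/N}\, \tau,
\]
and $m\tau \le m^{-1/4}$. Altogether,
\[
J(f) \ge J(g) + m\beta + c\, \Big(|F|_1 + \sum_i A_i^{2/r}\Big) - o(\tau).
\]
One of the four terms of $\Theta$ is at least $\tau/4$, and in each case the conclusion follows from $(H_3)$.
\end{proof}

We now construct the test functions. For $\Lambda, R > 0$, define $\eps$ by $\Lambda = \eps^{(N-2)/2}$, and let $W_{\Lambda,R}$ be the positive multiple of $U_\eps^{q-1} \ind_{B(0,R)}$ with $|W_{\Lambda,R}|_r^r = M$. Then
\begin{equation} \label{mass}
|W_{\Lambda,R}|_1 = \Lambda\, \psi(R/\eps), \qquad \psi(t) = M^{1/r} \Big(\int_{B(0,t)} U^q\Big)^{-1/r} \int_{B(0,t)} U^{q-1}.
\end{equation}
As $t \to \infty$, $\psi(t)$ has a finite positive limit and $t\psi'(t) \to 0$. Since $\Gamma \ge 0$ and the normalizing factor is at least $1$,
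\begin{equation} \label{trunc}
\ip{\Gamma W_{\Lambda,R}}{W_{\Lambda,R}} \ge M - 2 \int_{|x| > R} U_\eps^q\, dx \ge M - C (\eps/R)^N.
\end{equation}

Let $x = (x_1,\dots,x_m)$ be distinct points of $\Omega$ with $\phi(x_i) > m^{-3/4}$. Put $\ell = m^{-4/5}$ and
\begin{gather*}
E(x) = \omega + \sum_{i \ne j} \big(|x_i - x_j|^{2-N} - \ell^{2-N}\big)_+, \qquad \Lambda^\ast(x) = \frac{K}{E(x)} \sum_i \phi(x_i),\\
R_i = \tfrac14 \min\big\{\rho,\, \min_{j \ne i} |x_i - x_j|\big\}.
\end{gather*}
The constant $K$ will be chosen in the next lemma. For large $m$, the balls $B(x_i,R_i)$ are disjoint and lie in $\Omega$. Let $\Xi$ be the open set of all $\xi = (x,\alpha,\Lambda,\sigma)$ with $x$ as above, $\alpha \in (1/2,3/2)^m$, $0 < \Lambda < \Lambda^\ast(x)$, and $\sigma$ in the interior of $P$. Define
\[
\gamma(\xi) = \sum_i \alpha_i W_i + \hat g, \qquad W_i = W_{\Lambda,R_i}(\cdot - x_i), \qquad \hat g = g_\sigma \ind_{\Omega \setminus \bigcup_i B(x_i,R_i)}.
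\]
The map $\gamma : \Xi \to \Co$ is continuous, and it is invariant under permutations of the pairs $(x_i,\alpha_i)$. Let $e(t) = M (t^r/r - t^2/2)$. This function has its strict maximum $\beta$ at $t = 1$.

\begin{lemma} \label{upper}
There is a choice of $K$ for which the following holds for all large $m$. If $\xi \in \Xi$ and $\pi(x_1) = \cdots = \pi(x_m)$, then
\begin{equation} \label{up}
J(\gamma(\xi)) \le J(g_\sigma) + \sum_i e(\alpha_i) + C s(1-s)\, \frac{m^2 b^2}{E(x)} + C m^{1-N},
\end{equation}
where $b = \phi(x_1)$ and $s = \Lambda/\Lambda^\ast(x)$. Moreover, $\max_i \eps/R_i \to 0$ as $m \to \infty$, uniformly in such $\xi$.
\end{lemma}

\begin{proof}
We first let $K$ be arbitrary. The constants below do not depend on $K$, although the required size of $m$ does. Write $E = E(x)$.

Let $n(t)$ be the number of ordered pairs $i \ne j$ with $|x_i - x_j| \le t$. The points lie on one fiber, so Lemma \ref{sweep} $(ii)$ and the Cauchy-Schwarz inequality give $n(t) \ge c\, m^2 t - m$ for $t \le 1$. Therefore
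\begin{equation} \label{count}
E - \omega = (N-2) \int_0^\ell n(t)\, t^{1-N}\, dt \ge c\, m^2 \int_{C/m}^\ell t^{2-N}\, dt \ge c\, \omega, \quad \text{so } E - \omega \ge cE.
\end{equation}
We have $\Lambda \le CK m^{2-N}$ and $\Lambda^2 E \le CK^2 m^2/\omega \to 0$. Since $\rho/\ell \to 0$, we also have $\sum_i R_i^{2-N} \le CE$. Hence
\[
\sum_i (\eps/R_i)^{N-2} \le C \Lambda^2 E \to 0, \qquad \sum_i (\eps/R_i)^N = o(1)\, \Lambda^2 E.
\]
This proves the last assertion of the lemma, and \eqref{mass} then gives $c\Lambda \le |W_i|_1 \le C\Lambda$.

On the support of $W_i$ we have $c\, m^{-3/4} \le d \le Cb$. By \eqref{green}, \eqref{self}, and \eqref{trunc},
\[
\ip{GW_i}{W_i} \ge M - C (\eps/R_i)^N - C m^{3(N-2)/4} \Lambda^2 - C \Lambda^{1 + 1/(N-2)}.
\]
Since $m^{1 + 3(N-2)/4} = o(\omega)$ and $\Lambda^{1/(N-2)} = O(1/m) = o(b)$, it follows that
\begin{equation} \label{diag}
\sum_i \alpha_i^2 \ip{GW_i}{W_i} \ge M \sum_i \alpha_i^2 - o(1)\, \Lambda^2 E - mb\Lambda.
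\end{equation}

Now let $i \ne j$, and let $y$ and $y'$ lie in the supports of $W_i$ and $W_j$. Then $|y - y'|$ is between $\frac12 |x_i - x_j|$ and $\frac32 |x_i - x_j|$. If $|x_i - x_j| \le \ell$, then \eqref{green} gives $G(y,y') \ge \frac12 \Gamma(y - y')$, because $\ell = o(m^{-3/4})$. Otherwise it gives $G(y,y') \ge -C\ell^{-a}$. Since $m^2 \ell^{-a} = o(\omega)$, \eqref{count} yields
\begin{equation} \label{off}
\sum_{i \ne j} \alpha_i \alpha_j \ip{GW_i}{W_j} \ge c \Lambda^2 (E - \omega) - C m^2 \ell^{-a} \Lambda^2 \ge c \Lambda^2 E.
\end{equation}

Finally, $\hat g$ and $g_\sigma$ are uniformly bounded and differ on a set of measure at most $Cm\rho^N$. So $J(\hat g) \le J(g_\sigma) + C m^{1-N}$. Also $|G\hat g + w| \le Cd$, by the $C^1$-estimate for the linear problem. Combining these bounds with \eqref{diag} and \eqref{off} gives
\[
J(\gamma(\xi)) \le J(g_\sigma) + \sum_i e(\alpha_i) + C_1 mb\Lambda - c_1 E\Lambda^2 + C m^{1-N},
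\]
with $C_1, c_1 > 0$ independent of $K$. Taking $K = C_1/c_1$ gives \eqref{up}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{main}]
By Lemma \ref{upper} and $(H_1)$, there is $C_0$ such that $J(\gamma(\xi)) \le c_\ast + C_0 m^2/\omega$ whenever the points $x_i$ lie on one fiber. Let $m$ be large, and suppose that no solution has energy in $[c_\ast + c_0\tau,\, c_\ast + C_0 m^2/\omega] + \beta\Z$. Let $\eta$ be the deformation that Lemma \ref{deform} gives for this interval.

Let $X = \Xi \times \mathcal T$. Define $H(\xi,\theta,t)$ to consist of the vector
\begin{equation} \label{fiber}
\Big(\pi(x_i) - \frac1m \sum_j \pi(x_j)\Big)_{i=1}^m,
\end{equation}
which lies in the space of $m$-tuples in $\R^{N-1}$ with sum zero, together with the left-hand sides of \eqref{link} for $f = \eta(\gamma(\xi),t)$. Both $X$ and the target of $H$ have dimension
\[
(N-1)(m-1) + (N+1)\, m + 1 + k.
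\]
The product of the symmetric group on $m$ letters and $\Sigma$ acts freely on $X$. The map $H$ is equivariant when the first factor permutes the entries of \eqref{fiber} and the second permutes the equations attached to the balls $B_i$. At a zero of $H$, the points $x_i$ lie on one fiber and $J(f) \ge c_\ast + c_0\tau$ by Lemma \ref{lower}. So $H(\cdot,1)$ has no zeros. We will reach a contradiction by verifying the hypotheses of Proposition \ref{parity}.

\smallskip
{\em The zero set is compact.} At a zero, $J(\gamma(\xi)) \ge c_\ast + c_0\tau$. The last two terms of \eqref{up} tend to zero as $m \to \infty$, so $\sigma$ is close to $0$ and every $\alpha_i$ is close to $1$. Since $m^{1-N} = o(\tau)$, \eqref{up} also gives
\[
s(1-s)\, \frac{m^2 b^2}{E(x)} \ge c\tau.
\]
As $E(x) \ge m^{N-1}$, this implies $b \ge c\, m^{-5/8} > 2 m^{-3/4}$. For fixed $m$, it also keeps $s$ away from $0$ and $1$, and it bounds $E(x)$, which keeps the points $x_i$ apart. So $\xi$ stays in a compact subset of $\Xi$.

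\smallskip
{\em The zeros at $t = 0$ form one orbit.} Let $H(\xi,\theta,0) = 0$. Since $A_i < M$, the function $\gamma(\xi)$ does not vanish identically in $\frac12 B_i$. As $g_\sigma = 0$ in $B_0$, one of the balls $B(x_j,R_j)$ meets $\frac12 B_i$. Its diameter is at most $\rho/2$, so it is contained in $B_i$. Thus each $B_i$ contains exactly one of these balls, and we relabel the $x_j$ accordingly. Now \eqref{link} gives $\alpha_i = 1$, $x_i = z_i(\theta)$, and $L(g_\sigma) = 0$. Hence $\sigma = 0$ and $R_i = \rho/4$.

Let $Q$ be the linear part of $\pi \circ \iota$, and let $\mathbf e$ be a unit vector spanning its kernel. By \eqref{haar}, the vector \eqref{fiber} vanishes exactly when $Q\theta_v = 0$ for all $v$, that is, when $\theta \in \{\pm\mathbf e\}^{m-1}$. These $2^{m-1}$ points form one orbit of $\Sigma$, since the action is free.

The remaining equation is $m\, |W_{\Lambda,\rho/4}|_1 = \tau$. By \eqref{mass} and the last assertion of Lemma \ref{upper}, its left-hand side is comparable to $m\Lambda$ and has a positive derivative on $(0,\Lambda^\ast(x))$. For $x = z(\theta)$ we have $\phi(x_i) \ge c$ and $E(x) \le Cm^N$, so $m\Lambda^\ast(x) \ge c\, m^{2-N} = c\, m^{1/4}\, \tau$. Hence the equation has exactly one solution $\Lambda$, and the zeros form one orbit.

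\smallskip
{\em These zeros are nondegenerate.} Near one of them, $R_i = \rho/4$ and $B(x_i,R_i) \subset \frac12 B_i$. So the components of $H(\cdot,0)$ are
\begin{gather*}
L(g_\sigma), \qquad M(\alpha_i^r - 1), \qquad M\alpha_i^r\, (x_i - z_i(\theta)), \qquad \text{the vector \eqref{fiber}},\\
|W_{\Lambda,\rho/4}|_1 \sum_i \alpha_i + \frac{\tau}{\delta^2}\, |g_\sigma - f_0|_r^2 - \tau,
\end{gather*}
all of which are $C^1$. Consider a tangent vector in the kernel of the derivative. The first three components give $\dot\sigma = 0$, $\dot\alpha = 0$, and $\dot x_i = \dot z_i$. The fourth then gives $Q\dot\theta_v = 0$ by \eqref{haar}, and so $\dot\theta_v = 0$ because $\dot\theta_v \perp \mathbf e$. The last gives $\dot\Lambda = 0$. So the derivative is invertible.

\smallskip
Proposition \ref{parity} now gives a zero of $H(\cdot,1)$, which is the desired contradiction. Since $c_\ast = \Phi(u_0) + m\beta$, the proof is complete.
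\end{proof}

It remains to verify $(H)$.

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Let $u_0$ be the given solution and let $V = (q-1)(u_0)_+^{q-2}$. The operator $V^{1/2} G V^{1/2}$ is compact and self-adjoint on $L^2(\Omega)$, and by nondegeneracy $1$ is not one of its eigenvalues. Let $\nu_1,\dots,\nu_k$ be its eigenvalues greater than $1$, counted with multiplicity, and let $\nu \in [0,1)$ be an upper bound for the others. Orthonormal eigenfunctions for the $\nu_j$ can be written as $V^{1/2} \psi_j$, where $\psi_j = \nu_j^{-1} G(V\psi_j) \in C^1(\overline\Omega)$. Set
\[
g_\sigma = \Big(u_0 + \sum_j \sigma_j \psi_j\Big)_+^{q-1}, \qquad L(g) = \big(\ip{g - f_0}{\psi_j}\big)_{j=1}^k.
\]
For every $g \in \Co$,
\begin{equation} \label{expand}
J(g) - J(f_0) = \int_\Omega Y(g,u_0)\, dx - \frac12 \ip{G(g - f_0)}{g - f_0}.
\end{equation}
We have $Y\big((u_0 + t)_+^{q-1},u_0\big) = (q-1) \int_0^t s\, (u_0 + s)_+^{q-2}\, ds$, and therefore
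\[
J(g_\sigma) - J(f_0) = \frac12 \sum_j (1 - \nu_j)\, \sigma_j^2 + o(|\sigma|^2), \qquad L(g_\sigma) = \sigma + o(|\sigma|).
\]
So if $P$ is small enough, then $g_\sigma = 0$ in $B_0$, and $(H_1)$ and $(H_2)$ hold.

To prove $(H_3)$, we use the elementary inequality
\begin{equation} \label{convex}
Y(g,u_0) \ge c\, (g + f_0)^{r-2} (g - f_0)^2.
\end{equation}
Let $g_n \to f_0$ in $\Co$, with $g_n \ne f_0$ and $L(g_n) = 0$. Define $t_n > 0$ by $\int Y(g_n,u_0) = t_n^2/2$, so that $t_n \to 0$, and let $\chi_n = (g_n - f_0)/t_n$. By \eqref{convex}, the restriction of $\chi_n$ to $\{g_n \le 2|f_0|_\infty + 1\}$ is bounded in $L^2$, and the integral of $|\chi_n|^r$ over the complement is at most $C t_n^{2-r} \to 0$. Along a subsequence, the restrictions converge weakly in $L^2$ to some $\chi$. Then $\ip{G\chi_n}{\chi_n} \to \ip{G\chi}{\chi}$ and $\ip{\chi}{\psi_j} = 0$. For $v \in L^\infty(\Omega)$, the inequality $Y(g_n,u_0 + t_n v) \ge 0$ gives
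\[
Y(g_n,u_0) \ge t_n^2 \Big(v\chi_n - \frac12\, Vv^2 + o(1)\Big),
\]
with $o(1)$ uniform in $\Omega$. So $2\ip{v}{\chi} - \int Vv^2 \le 1$ for all such $v$. It follows that $\chi = V^{1/2}\zeta$ with $|\zeta|_2 \le 1$. As $\zeta$ is orthogonal to every $V^{1/2}\psi_j$, we get $\ip{G\chi}{\chi} \le \nu$. In view of \eqref{expand}, this proves that
\[
J(g) - J(f_0) \ge \frac{1 - \nu}{2} \int_\Omega Y(g,u_0)\, dx
\]
for all $g \in \Co$ near $f_0$ with $L(g) = 0$. The last integral is at least $\frac1r \int_{B_0} g^r$, since $u_0 < 0$ in $B_0$. It is also at least $c\, |g - f_0|_r^2$, by \eqref{convex} and H\"older's inequality. So $(H_3)$ holds, and Proposition \ref{main} applies.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C1}]
A nonpositive solution is nondegenerate because $\lambda$ is not an eigenvalue, and it is negative somewhere because $h \ne 0$. For $h = t\varphi_1 + h_0$ we have $w = t\varphi_1/(\lambda_1 - \lambda) + Gh_0$, and $|Gh_0| \le C |h_0|_\infty\, \varphi_1$ by Hopf's lemma. So in the stated cases $w$ is negative, and hence is a solution.
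\end{proof}

\section{Proof of Theorem \ref{T2}}

In this section $h = w = 0$. We will apply Proposition \ref{main} to a least energy solution. Such a solution may be degenerate, so $(H_3)$ needs a different proof, which is based on the following lemma.

\begin{lemma} \label{cut}
Let $u_0$ be a solution with $u_0 < 0$ on $\overline{2B_0} \subset \Omega$, and let $f_0 = (u_0)_+^{q-1}$. If $g \in \Co$ and $|g - f_0|_r$ is sufficiently small, then there is a ball $B$ with $B_0 \subset B \subset 2B_0$ such that
\[
J(g) \ge J(g \ind_{\Omega \setminus B}) + \frac{1}{2r} \int_B g^r\, dx.
\]
\end{lemma}

\begin{proof}
Let $\delta = |g - f_0|_r$, $O_j = (1 + 2^{-j}) B_0$, and $T_j = \int_{O_j} g^r$. Then $T_0 \le \delta^r$. If $T_{j+1} \le 2^{-N} T_j$ for all $j \ge 0$, then $g = 0$ in $B_0$ and we take $B = B_0$. Otherwise let $n$ be the first index with $T_{n+1} > 2^{-N} T_n$. Take $B = O_{n+1}$ and write $g' = g \ind_B$. Then
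\begin{gather*}
J(g) - J(g - g') = \frac1r\, T_{n+1} - \ip{G(g - g')}{g'} - \frac12 \ip{Gg'}{g'},\\
G(g - g') = u_0 + G\big((g - f_0) \ind_{\Omega \setminus O_0}\big) + \sum_{j=0}^n G(g \ind_{O_j \setminus O_{j+1}}).
\end{gather*}
We estimate the last expression in $B$ using \eqref{far}. Its second term is at most $C\delta$. For $j < n$, the $j$th term of the sum is at most $C\, 2^{j(N-2)/2}\, T_j^{1/r} \le C\, 4^{-j} \delta$. So for small $\delta$, these terms and $u_0$ have a negative sum in $B$. Hence
\[
J(g) - J(g - g') \ge \frac1r\, T_{n+1} - C\, T_n^{1/r}\, T_{n+1}^{1/r} \ge \frac1r\, T_{n+1} - C\, T_{n+1}^{2/r} \ge \frac{1}{2r}\, T_{n+1}. \qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Let $u$ be a nontrivial solution. Since $\lambda$ is not an eigenvalue, $u_+ \ne 0$. Testing with $\varphi_1$ gives $(\lambda_1 - \lambda) \int u\varphi_1 = \int u_+^{q-1} \varphi_1 > 0$, so $u$ changes sign. Moreover, $f = u_+^{q-1}$ satisfies
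\begin{equation} \label{nehari}
\ip{Gf}{f} = |f|_r^r = N\Phi(u) > 0.
\end{equation}

Let $\mu = \sup\, \{\ip{Gf}{f} : f \in \Co,\ |f|_r = 1\}$. We claim that $\mu > 1/S$. In case $(i)$, the proof of \cite[Theorem 1.1]{PYZ} with $p = 2$ gives a solution with $0 < \Phi(u) < \beta$. By \eqref{nehari}, $\mu \ge (N\Phi(u))^{-2/N} > 1/S$. In case $(ii)$, let $f$ be the positive part of an eigenfunction for $\lambda_j$. The eigenfunction expansion of $G$ shows that $\ip{Gf}{f} \to +\infty$ as $\lambda \nearrow \lambda_j$, which proves the claim.

Let $t_0 = \mu^{-N/2}$ and $\mathcal N = \{f \in \Co : |f|_r^r = t_0\}$. We have
\begin{equation} \label{zeta}
J(f) \ge \zeta(|f|_r^r) \quad \forall f \in \Co, \qquad \text{where } \zeta(t) = \frac tr - \frac\mu2\, t^{2/r}.
\end{equation}
The function $\zeta$ has its maximum at $t_0$, and $\inf_{\mathcal N} J = \zeta(t_0) = t_0/N < \beta$.

We show that every minimizing sequence $(f_n) \subset \mathcal N$ has a convergent subsequence. The functional $I(f) = \mu |f|_r^2 - \ip{Gf}{f}$ is nonnegative on $\Co$, and its derivative is uniformly continuous on bounded sets. We have $I(f_n) \to 0$ and $I'(f_n) = 2J'(f_n)$. So for $0 < t < 1$,
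\[
0 \le I\big(f_n + t(\tilde f_n - f_n)\big) = I(f_n) - 2t D(f_n) + o(t)
\]
as $t \to 0$, uniformly in $n$. Hence $D(f_n) \to 0$. All solutions have nonnegative energy and $t_0/N < \beta$, so Lemma \ref{PS} applies with $j = 0$. Thus a subsequence converges to $u_+^{q-1}$ for some solution $u$. In particular, minimizers exist and all of them have this form.

Suppose that \eqref{1.2} has only finitely many solutions. Let $f_0 = (u_0)_+^{q-1}$ be a minimizer, which is then isolated among the minimizers. Since $u_0$ changes sign, we can choose $B_0$ as in Section 2. We verify $(H)$ with
\[
k = 1, \qquad P = [-1/2,1/2], \qquad g_\sigma = (1 + \sigma) f_0, \qquad L(g) = |g|_r - |f_0|_r.
\]
Condition $(H_1)$ follows from \eqref{nehari}, and $(H_2)$ is immediate. The second assertion of $(H_3)$ follows from the compactness of minimizing sequences and the isolation of $f_0$. For the first, let $g \in \mathcal N$ with $|g - f_0|_r \le \delta$. Take $B$ from Lemma \ref{cut} and put $T = \int_B g^r \le \delta^r$. By \eqref{zeta} and $\zeta'(t_0) = 0$,
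\[
J(g) \ge \zeta(t_0 - T) + \frac{T}{2r} \ge J(f_0) - CT^2 + \frac{T}{2r} \ge J(f_0) + \frac{1}{4r} \int_{B_0} g^r\, dx
\]
when $\delta$ is small. So $(H)$ holds, and Proposition \ref{main} gives infinitely many solutions. This contradiction completes the proof.
\end{proof}

\end{document}
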